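# Universality of the least singular value for random band matrices

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Overview and main result. 3. Law of a column of the inverse. 4. Regularization. 5. Concentration. 6. Analysis of singular values. Appendix A. Preliminary estimates.

## 1. Introduction

Lower bounds for the least singular value of a matrix with i.i.d. entries are now very precise [RV, SSS], and the Spielman–Teng conjecture was recently settled [HC, Go]. Much less is known when the entries vanish according to a geometric pattern. Bounds for structured and banded matrices appear in [RZ, Co, JJLO, Ti, Ha]. They allow general entries or shifts, but they do not identify the order of the least singular value of a narrow band matrix.

A finer question concerns its limiting distribution. Edelman [Ed] computed it for Gaussian matrices, and Tao and Vu [TV] proved universality for i.i.d. entries. Che and Lopatto extended universality to sparse matrices [CL1] and to sums of bi-unitarily invariant matrices [CL2]. All of these models are of mean-field type. Physicists predict that the same law governs finite-range random operators with chiral symmetry whenever their conductance is large [SV]. The zero-energy behavior of such operators has been studied since the work of Gade and Wegner [GW].

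In this work we prove the prediction for complex Gaussian block band matrices, up to logarithmic factors in the conductance. Let $M$ be an $N\times N$ matrix made of $W\times W$ blocks indexed by the torus $(\mathbb Z/L\mathbb Z)^d$, in which only neighboring sites interact. We show that its least singular value satisfies
$$
\mathbb P\big(N\lambda_1(M)\le r\big)\to 1-e^{-r^2}
$$
in the following ranges.

| dimension | block size |
|---|---|
| $d=1$ | $W\gg\sqrt{N\log N}$ |
| $d=2$ | $W\gg\log^2N$ |
| $d\ge3$ | $W\ge C\log^2N$ |

In the same ranges, the smallest singular values converge jointly to the hard-edge Bessel process, and their singular vectors are completely delocalized. We know of no earlier proof of hard-edge universality for band matrices with $W=o(N)$.

Hermitian band matrices have a large literature. Following [BYY], delocalization and bulk universality were proved for $W\ge N^{1/2+c}$ in one dimension [YY, ER], and for bandwidths at least a small power of the system size in higher dimensions [DYYY1, DYYY2]. Localization in one dimension is treated in [Sc, Dr], and for chiral models at zero energy in [Sh]. Exponential lower bounds on localization lengths in two dimensions are given in [LY].

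The proof in [CL2] combines a local law with Dyson Brownian motion. Ours uses neither. We compute the exact law of the norms of the blocks of a column of $M^{-1}$. It is the marginal of a positive measure, the product of a convex gradient model, a random integer flow, and the determinant of a random walk generator. The determinant is nonlocal, but it is log-concave in the logarithms of its entries. This lets us dominate the whole measure by a log-concave one.

Several ingredients have precedents. Kac–Rice densities of complex Gaussian systems were expressed through determinants and mixed volumes in [EK, MR]. Convexity, and bounds on a determinant in terms of effective resistance, were used for hyperbolic sigma models in [SZ, DSZ]. We also use the loop expansion [LJ], resistance bounds for non-reversible chains [GL], concentration from the Prékopa–Leindler inequality [Ma], and Poisson summation as in the smoothing of lattice Gaussians [MiR]. The reduction to a smaller Gaussian matrix in Section 6 is in the spirit of [TV].

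The complex Gaussian law and the block structure are essential to our argument. We do not treat fixed $W$ in $d\ge3$.

## 2. Overview and main result

### 2.1. Overview

Section 3 derives the exact formula. Section 4 replaces its sum over integer flows by an integral. Section 5 proves concentration for the resulting measure, and concludes that the columns of $M^{-1}$ are spread evenly over the blocks. Section 6 deduces the results on singular values. Appendix A contains two elementary estimates.

### 2.2. Model

Let $\Lambda$ be a finite abelian group of order $n\ge2$. Let $s$ be a probability distribution on $\Lambda$ with support $\mathcal S$. We assume:

1. $0\in\mathcal S$, and $\mathcal S$ generates $\Lambda$.
2. $s(a)\ge\alpha$ for all $a\in\mathcal S$, where $\alpha>0$ is fixed.

Set $S_{yx}=s(x-y)$ and $N=nW$. The matrix $M=(M_{yx})_{y,x\in\Lambda}$ consists of $W\times W$ blocks. Its entries are independent centered circular complex Gaussians, and those in $M_{yx}$ have variance $S_{yx}/W$. We write $\lambda_1\le\lambda_2\le\cdots$ for singular values and $\Pi_x$ for the projection onto block $x$. The matrix $M$ is almost surely invertible, and we put $G=M^{-1}$.

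For $h\in\mathbb R^\Lambda$ let $\operatorname{osc}h=\max h-\min h$, and define
$$
\mathcal E(h)=\sum_{x\in\Lambda}\sum_{a\in\mathcal S}(h_{x+a}-h_x)^2,\qquad
R_{xx'}=\sup_{h\text{ nonconstant}}\frac{(h_x-h_{x'})^2}{\mathcal E(h)},\qquad R=\max_{x,x'}R_{xx'}.
$$
Thus $R$ is the largest effective resistance of the Cayley graph. We have $R\ge\alpha/2$ and
$$
(\operatorname{osc}h)^2\le R\,\mathcal E(h).\tag{2.1}
$$
For nearest-neighbor steps on $(\mathbb Z/L\mathbb Z)^d$, the order of $R$ is $L$, $\log L$ and $1$ for $d=1$, $d=2$ and $d\ge3$ respectively.

Fix $A\ge1$. The constants $C,c>0$ depend only on $\alpha$ and $A$. Except in Section 3, we assume that
$$
W\ge C_0\,(R+\log N)\log N\tag{2.2}
$$
for a sufficiently large $C_0=C_0(\alpha,A)$. Our error parameter is
$$
\varepsilon=\Big(\frac{R\log N}{W}\Big)^{1/2}.
$$

### 2.3. Main result

The main theorem is proved at the end of Section 6.

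**Theorem 2.1.** *Assume (2.2). For all $r\ge0$,*
$$
\Big|\mathbb P\big(N\lambda_1(M)\le r\big)-\big(1-e^{-r^2}\big)\Big|\le C\varepsilon^{1/2},
\qquad
\mathbb P\big(N\lambda_1(M)\le r\big)\le Cr^2+N^{-A}.
$$

It follows from a coupling with a Gaussian matrix that has no band structure.

**Theorem 2.2.** *Assume (2.2). On the probability space of $M$ there is a $W\times W$ matrix $X$ of i.i.d. standard complex Gaussians with the following properties. Put $\tau=W^{-1}\operatorname{Tr}(XX^*)^{-1}$. With probability at least $1-N^{-A}$, we have $\|G\|_{\rm HS}^2\le4N^2\tau$ and*
$$
\max_{j\le W}\Big|\frac1{N^2\lambda_j(M)^2}-\frac1{W\lambda_j(X)^2}\Big|\le C\varepsilon\tau .\tag{2.3}
$$
*On the same event, the right singular vectors $v_j$ of $M$ satisfy*
$$
\max_{x\in\Lambda}\big|\langle v_j,(n\Pi_x-I)v_{j'}\rangle\big|\le C\varepsilon\tau N^2\lambda_j(M)\lambda_{j'}(M)\tag{2.4}
$$
*for all $j,j'$, and so do the left singular vectors. Moreover, $\mathbb P(\tau\ge t)\le16/t$ for all $t>0$.*

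Suppose that $\varepsilon\to0$, and fix $p$. The vector $(4W\lambda_j(X)^2)_{j\le p}$ converges in law to the first $p$ points of the Bessel process with parameter $0$ [Fo]. By (2.3), so does $(4N^2\lambda_j(M)^2)_{j\le p}$.

By (2.4), with probability tending to one, every block then carries mass $(1+o(1))/n$ of each of $v_1,\dots,v_p$. The law of $M$ is invariant under block-diagonal unitaries. It follows that $\|v_j\|_\infty^2\le C\log N/N$ with probability tending to one.

The main input concerns a single column of $G$.

**Theorem 2.3.** *Fix an index $i$, and set $u_x=\log\|\Pi_xGe_i\|^2$.*

*(i) Under (2.2), $\mathbb P(\operatorname{osc}u>C\varepsilon)\le N^{-A}$.*

*(ii) For every $W\ge1$, $x\ne x'$ and $t>0$, we have $\mathbb P(|u_x-u_{x'}|\le t)\le Ct\sqrt{W/R_{xx'}}$.*

Part (ii) shows that part (i) is sharp up to the factor $\sqrt{\log N}$. In particular, the columns of $G$ cannot be asymptotically flat unless $W\gg R$. This means $W\gg\sqrt N$ in one dimension and $W\gg\log L$ in two. We do not claim that Edelman's law itself fails below these thresholds.

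## 3. Law of a column of the inverse

### 3.1. Notation

Let $\mathcal I=\{(y,x):S_{yx}>0\}$, so that $|\mathcal I|\le n/\alpha$. Let $\mathcal T$ be the set of *tables*, meaning arrays $k\in\mathbb Z_{\ge0}^{\mathcal I}$ whose row and column sums all equal $W$. For $u\in\mathbb R^\Lambda$ define
$$
f_y(u)=\log\sum_xS_{yx}e^{u_x},\qquad p_{yx}(u)=S_{yx}e^{u_x-f_y(u)},\qquad \mathcal H(u)=\sum_yf_y(u)-\sum_xu_x .
$$
The functions $p_{yx}$ and $\mathcal H$ are unchanged when a constant is added to $u$. We regard $u$ as an element of $\mathbb R^\Lambda/\mathbb R$. Each $f_y$ is convex, and its second derivative in the direction $h$ is the variance of $h$ under the probability vector $p_{y\cdot}$.

For $\kappa\in[0,\infty)^{\mathcal I}$, define jump rates and a generator on $\Lambda$ by
$$
q_{xx'}=\sum_y\kappa_{yx}p_{yx'}(u),\qquad q_x=\sum_{x'}q_{xx'}=\sum_y\kappa_{yx},\qquad (\mathcal Lh)_x=\sum_{x'}q_{xx'}(h_x-h_{x'}).
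$$
Let $\mathcal L^{(o)}$ be $\mathcal L$ with row and column $o$ deleted. The matrix-tree theorem gives
$$
Z_o(\kappa,u):=\det\mathcal L^{(o)}=\sum_T\prod_{x\ne o}q_{x,T(x)}.\tag{3.1}
$$
Here $T$ runs over the spanning trees directed toward $o$, and $T(x)$ is the parent of $x$. By the Markov chain tree theorem, $(Z_x)_{x\in\Lambda}$ is a stationary measure: $\sum_xZ_x\mathcal L_{xx'}=0$.

Finally, for $e\in\mathcal I$ put $\ell_e(t)=\log\Gamma(t+1)-t\log(WS_e)$.

### 3.2. The exact formula

**Proposition 3.1.** *Almost surely all entries of $G$ are nonzero. If $i$ lies in block $o$, then the field $u$ of Theorem 2.3 has a density on $\mathbb R^\Lambda/\mathbb R$ proportional to $\sum_{k\in\mathcal T}w(k,u)$, where*
$$
w(k,u)=\exp\Big(-W\mathcal H(u)-\sum_{e\in\mathcal I}\ell_e(k_e)\Big)\,\frac{k_{oo}}{Wp_{oo}(u)}\,Z_o(k/W,u).\tag{3.2}
$$

*Proof.* Delete a row from block $o$ and a column from block $x$. Choose a simple path from $x$ to $o$ with steps in $\mathcal S$. For each step, match a row in its initial block to a column in its final block. Match all other rows within their own blocks. This shows that the minor is a nonzero polynomial in the entries, and proves the first claim.

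Let $B$ be $M$ without row $i$. Its kernel is spanned by $Ge_i$. Let $j_0$ be the first index of block $o$, normalize the kernel vector by $v_{j_0}=1$, and let $B'$ be $B$ without column $j_0$. Write $C_l(j)$ for the variance of $B_{lj}$, and put $\sigma_l=\sum_jC_l(j)|v_j|^2$.

On the open set where all $\sigma_l$ are positive, which has full probability, the kernel vector has the continuous density
$$
\rho(v)=\prod_l\frac1{\pi\sigma_l}\cdot\mathbb E\big[|\det B'|^2\,\big|\,Bv=0\big].
$$
This is the Kac–Rice formula. To check it, take a continuous $\varphi$ with compact support in that set and an approximate identity $\delta_\eta$. By a linear change of variables, $\int\varphi(v)\delta_\eta(Bv)|\det B'|^2dv$ converges boundedly to the value of $\varphi$ at the kernel vector. Now take expectations.

Given $Bv=0$, the rows are independent centered Gaussian vectors with covariances
$$
\Sigma_l(j,j')=C_l(j)\big(\delta_{jj'}-\bar v_jv_{j'}C_l(j')/\sigma_l\big).
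$$
Expand the determinant and its conjugate, and sum over one of the two permutations. This gives
$$
\mathbb E\big[|\det B'|^2\,\big|\,Bv=0\big]=\sum_\omega\det\big(\Sigma_{\omega^{-1}(j)}(j,j')\big)_{j,j'\ne j_0},\tag{3.3}
$$
where $\omega$ runs over the bijections from the rows of $B'$ to its columns.

Fix $u$ with $u_o=0$. We evaluate (3.3) at the vector $v^u$ that equals $e^{u_x/2}$ at the first index of each block $x$ and vanishes elsewhere. For a row $l$ in block $y$ we have $\sigma_l=e^{f_y}/W$. Let $y(x)$ be the block of the row that $\omega$ sends to the first column of block $x$. After conjugation by $\operatorname{diag}(e^{u_x/2})$, the term of (3.3) indexed by $\omega$ becomes
$$
\prod_lC_l(\omega(l))\cdot\det\big(\delta_{xx'}-p_{y(x),x'}\big)_{x,x'\ne o}.\tag{3.4}
$$

Let $k'_{yx}$ count the rows of block $y$ that $\omega$ sends to block $x$. The row and column sums of $k'$ equal $W$, except that they equal $W-1$ at $o$. The number of bijections with a given $k'$ is a constant times $\prod_e1/k'_e!$. For a uniformly chosen one, the labels $y(x)$, $x\ne o$, are independent with laws $k'_{\cdot x}/W$.

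The determinant in (3.4) is linear in each row, so its average is $Z_o(k'/W,u)$. Therefore
$$
\rho(v^u)\propto e^{f_o}\prod_ye^{-Wf_y}\sum_{k'}\prod_e\frac{S_e^{k'_e}}{k'_e!}\,Z_o(k'/W,u).\tag{3.5}
$$

The density of the kernel line with respect to the uniform measure on projective space is proportional to $\rho(v)\|v\|^{2N}$. By invariance under block-diagonal unitaries, it depends only on $u$. Under the uniform measure, $u$ has density proportional to $\prod_xe^{Wu_x}/(\sum_xe^{u_x})^N$. Hence our $u$ has density proportional to $\rho(v^u)\prod_xe^{Wu_x}$.

It remains to substitute (3.5). We have $e^{f_o}=S_{oo}/p_{oo}$. Let $k\in\mathcal T$ be obtained by adding one to $k'_{oo}$. This leaves $Z_o$ unchanged, and
$$
\prod_e\frac{S_e^{k'_e}}{k'_e!}=\frac{k_{oo}}{S_{oo}}\prod_e\frac{S_e^{k_e}}{k_e!}.
$$
Since $\sum_ek_e=N$, formula (3.2) follows. ∎

### 3.3. Lower bound on the fluctuations

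We use a shift argument of Mermin–Wagner type; compare [Sc].

*Proof of Theorem 2.3(ii).* Expand (3.1), and then each rate. This writes the density of $u$ as a positive combination of functions $e^{-\Psi}$, where
$$
\Psi=W\mathcal H+\log p_{oo}-\sum_{x\ne o}\log p_{y(x),T(x)}.
$$
Each $y$ occurs at most $1/\alpha$ times as a label $y(x)$. So the second derivative of $\Psi$ in a direction $h$ is at most $CW\mathcal E(h)$.

Choose $h$ with $h_x-h_{x'}=1$ and $\mathcal E(h)=1/R_{xx'}$. Condition on $\Psi$ and on the line $u+\mathbb Rh$. Then $u_x-u_{x'}$ has a density $e^{-\psi}$ with $\psi''\le K:=CW/R_{xx'}$. For every $t_0$,
$$
1\ge e^{-\psi(t_0)}\int e^{-\psi'(t_0)t-Kt^2/2}dt\ge e^{-\psi(t_0)}\sqrt{2\pi/K}.
$$
The density is therefore at most $\sqrt K$. ∎

## 4. Regularization

From now on we assume (2.2). In particular, $W$ is large and $n^2e^{-c\sqrt W}$ is as small as we wish.

### 4.1. A smooth weight

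Let $\zeta$ be a standard real Gaussian, and define
$$
\theta(t)=\mathbb E\min\big\{\max\{t+\sqrt W\zeta,\ \alpha W/8\},\ 2W\big\}.
$$
On the real line, $\alpha W/8\le\theta\le2W$ and $0\le\theta'\le1$. As a Gaussian convolution, $\theta$ is entire, and $|\theta'|\le2$ on the strip $|\operatorname{Im}t|\le\sqrt W$. Gaussian tail bounds give
$$
\theta(t)\ge t-e^{-cW}\ \text{ on }[0,W],\qquad |\theta(t)-t|+|\theta''(t)|\le e^{-cW}\ \text{ on }[\alpha W/4,\,3W/2].\tag{4.1}
$$

We have $\ell_e''(t)=\sum_{m\ge1}(t+m)^{-2}$, which is decreasing and Lipschitz on $[0,\infty)$. Define $\phi_e$ by $\phi_e''(t)=\ell_e''(\theta(t))$, requiring that $\phi_e$ and $\ell_e$ agree to first order at $t=WS_e$. Then $\phi_e$ is analytic on the strip, and
$$
c/W\le\phi_e''\le C/W\ \text{ on }\mathbb R,\qquad|\phi_e''|\le C/W\ \text{ on the strip}.\tag{4.2}
$$
Integrating twice and using (4.1), we obtain
$$
\phi_e\le\ell_e+e^{-cW}\ \text{ on }[0,W],\qquad|\phi_e-\ell_e|\le e^{-cW}\ \text{ on }[\alpha W/4,W].\tag{4.3}
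$$

For a real array $k$, put $\kappa_e=\theta(k_e)/W$ and define
$$
V_0(k,u)=W\mathcal H(u)+\sum_e\phi_e(k_e),\qquad
\widehat w(k,u)=e^{-V_0(k,u)}\,\frac{\kappa_{oo}}{p_{oo}(u)}\,Z_o(\kappa,u).
$$
By (3.1), $Z_o$ is a homogeneous polynomial of degree $n-1$ in $\kappa$ with nonnegative coefficients. Thus (4.1) and (4.3) imply, for $k\in\mathcal T$,
$$
w\le2\widehat w,\qquad\text{and}\qquad w\ge\widehat w/2\ \text{ if }\min_ek_e\ge\alpha W/4.\tag{4.4}
$$

### 4.2. A basis of short vectors

Translations act on arrays by $(\mathsf t_ak)_{yx}=k_{y-a,x-a}$. Let $\bar k$ be the average of the translates of $k$. Let $\mathcal V$ be the space of real arrays with zero row sums, zero column sums and $\bar k=0$.

**Lemma 4.1.** *The space $\mathcal V$ has a basis $b_1,\dots,b_m$ of integer arrays with $\|b_j\|_1\le12$.*

*Proof.* View $\mathcal I$ as the edge set of a bipartite graph, oriented from rows to columns. The arrays with zero row and column sums form its cycle space. Let $\mathcal V_1$ be the span of the integer cycles of $\ell^1$ norm at most $6$. It is translation invariant.

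Fix $a\in\mathcal S$. Every vertex $v$ is joined to its translate by $a$ by a path $\rho_v$ of length at most two. For an edge $e$ from $v$ to $v'$, the chain $\mathsf t_ae-e+\rho_v-\rho_{v'}$ is a cycle in $\mathcal V_1$. When we sum these cycles with weights given by a cycle $k$, the paths cancel. So $\mathsf t_ak-k\in\mathcal V_1$.

Since $\mathcal S$ generates $\Lambda$, this holds for every $a\in\Lambda$. Averaging over $a$ gives $k-\bar k\in\mathcal V_1$. Thus $\mathcal V\subset\mathcal V_1$, and $\mathcal V$ is spanned by the arrays $\gamma-\bar\gamma$, where $\gamma$ is an integer cycle of norm at most $6$.

Each $\gamma-\bar\gamma$ is a combination of arrays $\mathsf t_a\gamma'-\gamma'$, where $a\in\mathcal S$ and $\gamma'$ is a translate of $\gamma$. These arrays lie in $\mathcal V$ and have norm at most $12$. We select a basis from among them. ∎

### 4.3. From sums to integrals

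The integer arrays with row and column sums $W$ split into cosets $\mathcal C=k^0+\sum_j\mathbb Zb_j$. The average $\bar k$ is constant on each coset, and the affine hull of $\mathcal C$ is $\bar k+\mathcal V$. We normalize Lebesgue measure on this affine space using the coordinates given by the $b_j$.

**Lemma 4.2.** *Let $\psi\equiv1$, or let $\psi(k)=\mathbb P(k_e+\sqrt W\zeta\le\alpha W/3)$ for some $e\in\mathcal I$. For every coset $\mathcal C$ and every $u$,*
$$
\Big|\sum_{k\in\mathcal C}\psi\widehat w-\int_{\bar k+\mathcal V}\psi\widehat w\,dk\Big|\le Cne^{-c\sqrt W}\int_{\bar k+\mathcal V}\widehat w\,dk .
$$

*Proof.* Fix a real array $k$ and an index $j$, and put $F(t)=\widehat w(k+tb_j,u)$. At most $12$ entries depend on $t$. Let $t,\eta$ be real with $|\eta|\le\sqrt W/12$.

By (4.2), replacing $t$ by $t+i\eta$ changes $\operatorname{Re}V_0$ by $O(1)$. It multiplies each affected $|\kappa_e|$ by at most $2$. Since $Z_o$ has nonnegative coefficients and degree at most one in each $\kappa_e$, we get $|F(t+i\eta)|\le CF(t)$. Also $|\psi|\le2$ at these complex points.

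The function $F$ has Gaussian decay. Shifting the contour shows that the Fourier transform of $\psi F$ at $2\pi\nu$ is at most $Ce^{-c|\nu|\sqrt W}\int F$. By Poisson summation,
$$
\Big|\sum_{t\in\mathbb Z}\psi F-\int\psi F\,dt\Big|\le Ce^{-c\sqrt W}\int F\,dt,
$$
uniformly in $k$.

Now replace the $m\le Cn$ sums by integrals, one at a time. The case $\psi\equiv1$ shows that all the intermediate total masses agree up to a factor $1+O(ne^{-c\sqrt W})$. Adding the $m$ errors proves the lemma. ∎

## 5. Concentration

Call $\bar k$ *central* if $\|\bar k-WS\|_\infty\le\alpha W/10$. Fix a central $\bar k$. We work on the affine space
$$
\mathcal X=(\bar k+\mathcal V)\times(\mathbb R^\Lambda/\mathbb R),
$$
and give its tangent vectors the norm $|(\dot k,\dot u)|^2=W^{-2}\|\dot k\|_2^2+\mathcal E(\dot u)$. Translations act by isometries, and their only common fixed point is $z_*=(\bar k,0)$.

For $z=(k,u)$ we write $Z_x(z)=Z_x(\kappa,u)>0$, where $\kappa=\theta(k)/W$. Define
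$$
\Phi(z)=\max\Big\{\operatorname{osc}u,\ \ \operatorname{osc}\big(\log Z_x(z)\big)_{x\in\Lambda},\ \ W^{-1}\|k-\bar k\|_\infty\Big\},\qquad\mathcal G_\delta=\{\Phi\le\delta\}.
$$
Put $\delta_0=\alpha/10$ and $\mathcal G=\mathcal G_{\delta_0}$. The set $\mathcal G$ is a compact, translation invariant neighborhood of $z_*$. On $\mathcal G_{2\delta_0}$, every $k_e$ lies in $[0.7\alpha W,1.3W]$.

**Proposition 5.1.** *Let $\widehat\mu$ be the probability measure on $\mathcal X$ with density proportional to $\widehat w$. For $0<\delta\le\delta_0$,*
$$
\widehat\mu(\mathcal X\setminus\mathcal G_\delta)\le Cn\,e^{-cW\delta^2/R}.
$$

### 5.1. Green's function bounds

Let $\mathsf g_o=(\mathcal L^{(o)})^{-1}$, extended by zero to row and column $o$. Its entries are nonnegative.

**Lemma 5.2.** *On $\mathcal G_{2\delta_0}$, for all $o,x,x'$,*
$$
\mathsf g_o(x',x)\le CR,\qquad\big|\nabla\log(Z_x/Z_o)\big|\le C\sqrt R .
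$$

*Proof.* Let $\pi_x=Z_x/\max_{x'}Z_{x'}$, so that $c\le\pi_x\le1$. For $a\in\mathcal S$ we have $q_{x,x+a}\ge\kappa_{xx}p_{x,x+a}\ge c$. By stationarity of $\pi$, every real $h$ satisfies
$$
\sum_x\pi_xh_x(\mathcal Lh)_x=\frac12\sum_{x,x'}\pi_xq_{xx'}(h_x-h_{x'})^2\ge c\,\mathcal E(h).\tag{5.1}
$$

Take $x\ne o$ and $h=\mathsf g_o(\cdot,x)$. Then $h_o=0$. Since $\pi\mathcal L=0$, we have $\mathcal Lh=\mathbf 1_x-(\pi_x/\pi_o)\mathbf 1_o$. So (5.1) and (2.1) give
$$
c\,\mathcal E(h)\le h_x\le\operatorname{osc}h\le\sqrt{R\,\mathcal E(h)}.
$$
Hence $\mathcal E(h)\le CR$ and $\operatorname{osc}h\le CR$. This proves the first bound.

Next, differentiate the identity $\sum_yZ_y\mathcal L_{yy'}=0$ along a tangent vector $\dot z$, and pair the result with $h$. We obtain
$$
\frac{\dot Z_x}{Z_x}-\frac{\dot Z_o}{Z_o}=-\sum_{y,y'}\frac{\pi_y}{\pi_x}\,\dot q_{yy'}(h_y-h_{y'}).
$$
The rates vanish unless $y'-y\in\mathcal S-\mathcal S$. Also $|\dot\kappa_e|\le|\dot k_e|/W$, and $|\dot p_{yx}|$ is at most the oscillation of $\dot u$ on $y+\mathcal S$. Therefore $\|\dot q\|_2\le C|\dot z|$. By Cauchy–Schwarz, the right side is at most $C|\dot z|\sqrt{\mathcal E(h)}\le C\sqrt R\,|\dot z|$ in absolute value. ∎

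### 5.2. A global bound on the determinant

For $z_0\in\mathcal G$ and $z\in\mathcal X$, let
$$
D(z,z_0)=\frac1W\Big(V_0(z)-V_0(z_0)-\langle\nabla V_0(z_0),z-z_0\rangle\Big).
$$
Let $D_y\ge0$ be the corresponding first-order Taylor remainder of $f_y$. By (4.2),
$$
D(z,z_0)\ge\sum_yD_y+cW^{-2}\|k-k_0\|_2^2.\tag{5.2}
$$

The function $V_0$ is convex. Within distance one of $z_0$, all $p_e$ are at least $c$, so its Hessian there is at least $cW$. Integrating along the segment from $z_0$ to $z$ gives
$$
D(z,z_0)\ge c\min\{|z-z_0|^2,|z-z_0|\},\tag{5.3}
$$
$$
\tfrac12V_0(z)+\tfrac12V_0(z_0)-V_0\big(\tfrac{z+z_0}2\big)\ge cW\min\{|z-z_0|^2,1\}.\tag{5.4}
$$

The next lemma is the key step. It places no restriction on the point $z$.

**Lemma 5.3.** *For all $o\in\Lambda$, $z_0\in\mathcal G$ and $z\in\mathcal X$,*
$$
\log Z_o(z)\le\log Z_o(z_0)+\langle\nabla\log Z_o(z_0),z-z_0\rangle+CR\,D(z,z_0).
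$$

*Proof.* Let $P_{xx'}=q_x^{-1}\sum_y\kappa_{yx}p_{yx'}$ for $x,x'\ne o$. This is the transition matrix of an irreducible chain killed at $o$, so its spectral radius is less than one. Hence
$$
\log Z_o=\sum_{x\ne o}\log q_x-\sum_{j\ge1}\frac1j\operatorname{Tr}P^j.
$$
Treat $\log q_x$, $\log\kappa_e$ and $\log p_e$ as independent variables. Each $\operatorname{Tr}P^j$ is a sum of exponentials of linear functions of them. So the right side is concave, and lies below its tangent plane at $z_0$.

Marking values at $z_0$ by a superscript $0$, we obtain
$$
\log\frac{Z_o}{Z_o^0}\le\sum_xA_x\log\frac{q_x}{q_x^0}-\sum_eB_e\log\frac{\kappa_e}{\kappa_e^0}-\sum_eB'_e\log\frac{p_e}{p_e^0}.\tag{5.5}
$$
The coefficients are the partial derivatives of $\log\det\mathcal L^{(o)}$:
$$
A_x=q_x^0\,\mathsf g_o^0(x,x),\qquad B_{yx}=\kappa_{yx}^0\sum_{x'}p^0_{yx'}\mathsf g_o^0(x',x),\qquad B'_{yx'}=p_{yx'}^0\sum_x\kappa^0_{yx}\mathsf g_o^0(x',x).
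$$
By Lemma 5.2, they all lie in $[0,CR]$.

The two sides of (5.5) agree at $z=z_0$, so they have the same derivative there. It remains to bound the first-order Taylor remainder of the right side, as a function of $z$.

Since $-\log p_{yx}=f_y-u_x-\log S_{yx}$, the remainder of this term is exactly $D_y$. For $t_0\in[0.7\alpha W,1.3W]$ and all real $t$,
$$
|\theta(t)-\theta(t_0)-\theta'(t_0)(t-t_0)|\le C(t-t_0)^2/W.
$$
This follows from (4.1) when $|t-t_0|\le cW$, and from $|\theta'|\le1$ otherwise. Moreover, $\kappa_e$ and $q_x$ always stay in a fixed compact subset of $(0,\infty)$. So the remainders of all the $\log\kappa_e$ and $\log q_x$ add up to at most $CW^{-2}\|k-k_0\|_2^2$ in absolute value. The lemma now follows from (5.2). ∎

### 5.3. A log-concave majorant

Set $U=-\frac1n\sum_{x}\log Z_x$, which is translation invariant. For $z_0\in\mathcal G$, let $T_{z_0}$ be the affine function tangent to $U+\frac12V_0$ at $z_0$. Define
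$$
\widetilde V=\tfrac12V_0+\sup_{z_0\in\mathcal G}T_{z_0}.
$$
This function is finite, convex and translation invariant.

**Lemma 5.4.** *We have $\widehat w\le Ce^{-\widetilde V}$ on $\mathcal X$, and $\widehat w\ge ce^{-\widetilde V}$ on $\mathcal G$.*

*Proof.* Average Lemma 5.3 over $o$. Since $W\ge CR$, we get $U+\frac12V_0\ge T_{z_0}$ on $\mathcal X$, with equality at $z_0$. Thus $\widetilde V=U+V_0$ on $\mathcal G$. On $\mathcal G$ we also have $|\log Z_o+U|\le\delta_0$ and $\kappa_{oo}/p_{oo}\ge c$. This proves the lower bound.

For the upper bound, fix $z_0\in\mathcal G$ and write $D=D(z,z_0)$. Lemma 5.2 gives $|\nabla(\log Z_o+U)(z_0)|\le C\sqrt R$. Also $\log(\kappa_{oo}/p_{oo})\le C+C|z-z_0|$ at the point $z$. By (5.3), $\sqrt R\,|z-z_0|\le C(1+RD)$. Lemma 5.3 therefore yields
$$
\begin{aligned}
\log\widehat w(z)&\le-V_0(z)-U(z_0)-\langle\nabla U(z_0),z-z_0\rangle+C+CRD\\
&=-\tfrac12V_0(z)-T_{z_0}(z)+C+(CR-W/2)D.
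\end{aligned}
$$
The last term is nonpositive. Taking the infimum over $z_0$ completes the proof. ∎

### 5.4. Continuity argument

*Proof of Proposition 5.1.* The gradient at $z_*$ of a smooth translation invariant function is an invariant tangent vector, so it vanishes. Hence $T_{z_*}$ is constant, and
$$
\widetilde V(z)\ge\widetilde V(z_*)+\tfrac W2D(z,z_*).
$$
By (5.3), the probability measures $\mu_\beta\propto e^{-\beta\widetilde V}dz$ are well defined for $\beta\ge1$. The function $\beta\mapsto\mu_\beta(\mathcal G)$ is continuous, and tends to one as $\beta\to\infty$.

We use the Prékopa–Leindler inequality. It states that if nonnegative measurable functions satisfy $F_0(\frac{z+z'}2)^2\ge F_1(z)F_2(z')$ for all $z,z'$, then $(\int F_0)^2\ge\int F_1\int F_2$.

Let $E\subset\mathcal G$ and $0<\eta\le1$, and let $E'$ be the set of points at distance at least $\eta$ from $E$. Take $F_1=\mathbf 1_Ee^{-\beta\widetilde V}$ and $F_2=\mathbf 1_{E'}e^{-\beta\widetilde V}$. Since $\widetilde V-\frac12V_0$ is convex, (5.4) allows the choice $F_0=e^{-\beta\widetilde V-cW\eta^2}$. Thus
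$$
\mu_\beta(E)\,\mu_\beta(E')\le e^{-cW\eta^2}.\tag{5.6}
$$

Consider the following observables, of which there are at most $Cn$:
$$
u_x-\frac1n\sum_{x'}u_{x'},\qquad\log Z_x+U,\qquad k_e/W.
$$
By (2.1) and Lemma 5.2, their gradients are bounded by $C_1\sqrt R$ on $\mathcal G_{2\delta_0}$, for some large constant $C_1$. Let $\delta\le\delta_0$ and $\eta=\delta/(4C_1\sqrt R)\le1$. By continuity, a segment of length at most $\eta$ that starts in $\mathcal G$ stays in $\mathcal G_{2\delta_0}$. Each observable changes by at most $\delta/4$ along it.

Suppose that $\mu_\beta(\mathcal G)\ge1/2$. For each observable $F$, let $m_F$ be a median of $F$ under $\mu_\beta(\cdot\mid\mathcal G)$. By translation invariance, we may use the same median for all translates of $F$. The sets $\mathcal G\cap\{F\le m_F\}$ and $\mathcal G\cap\{F\ge m_F\}$ each have measure at least $1/4$. Applying (5.6) to both gives
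$$
\mu_\beta\big(|F-m_F|>\delta/2\big)\le8e^{-cW\delta^2/R}.
$$

If none of these exceptional events occurs, then any two translates of an observable differ by at most $\delta$. Since $\bar k_e$ is the average of the translates of $k_e$, this implies $\Phi\le\delta$. We have shown that
$$
\mu_\beta(\mathcal G)\ge\tfrac12\quad\Longrightarrow\quad\mu_\beta(\mathcal X\setminus\mathcal G_\delta)\le Cne^{-cW\delta^2/R}.\tag{5.7}
$$

For $\delta=\delta_0$, the right side of (5.7) is less than $1/4$ by (2.2). So the continuous function $\beta\mapsto\mu_\beta(\mathcal G)$ never takes a value in $[1/2,3/4]$. It tends to one, and therefore $\mu_1(\mathcal G)>3/4$. Now (5.7) applies with $\beta=1$, and Lemma 5.4 transfers the bound to $\widehat\mu$. ∎

*Proof of Theorem 2.3(i).* Extend $w$ by zero to integer arrays outside $\mathcal T$. For a coset $\mathcal C$ with central $\bar k$, let $I_{\mathcal C}=\int_{\mathcal X}\widehat w$. Lemma 4.2 with $\psi\equiv1$, together with (4.4) and Proposition 5.1, gives
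$$
\sum_{k\in\mathcal C}\int_{\operatorname{osc}u>\delta}w\,du\le Cne^{-cW\delta^2/R}\,I_{\mathcal C}.\tag{5.8}
$$

We need a matching lower bound on the total mass. The second test function in Lemma 4.2 is at least $1/2$ when $k_e<\alpha W/4$, and at most $e^{-cW}$ on $\mathcal G$. So the $\widehat w$-mass of the arrays in $\mathcal C$ with $\min_ek_e<\alpha W/4$ is at most
$$
Cn^2\big(e^{-cW/R}+e^{-c\sqrt W}\big)I_{\mathcal C}\le I_{\mathcal C}/4.
$$
The remaining arrays are tables. By (4.4) and Lemma 4.2, $\sum_{k\in\mathcal C}\int w\,du\ge I_{\mathcal C}/4$.

Combine this with (5.8), and sum over the central cosets. By Lemma A.1, the other cosets carry a fraction at most $e^{-cW}$ of the total mass. Proposition 3.1 now gives
$$
\mathbb P(\operatorname{osc}u>\delta)\le Cne^{-cW\delta^2/R}+e^{-cW}.
$$
Take $\delta=C\varepsilon$ with $C$ large. This is at most $\delta_0$ when $C_0$ is large enough. ∎

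## 6. Analysis of singular values

### 6.1. Pairs of columns

Write $g_i=Ge_i$. For $y\in\Lambda$, let $K_y=W^{-1}\sum_xS_{yx}\Pi_x$ be the covariance matrix of a row in block $y$.

**Lemma 6.1.** *With probability at least $1-N^{-A}/2$, for all $i,i'$ and $x$,*
$$
\big|\langle g_i,(n\Pi_x-I)g_{i'}\rangle\big|\le C\varepsilon\|g_i\|\|g_{i'}\|.\tag{6.1}
$$

*Proof.* We use Theorem 2.3(i) with exponent $A+10$. It gives (6.1) for $i=i'$.

Let $i\ne i'$, and let $y$ be the block containing $i'$. Condition on all rows except $i$ and $i'$. The kernel of these rows is the plane $\mathcal K=\operatorname{span}(g_i,g_{i'})$. By Markov's inequality, outside an event of probability $10N^{-A-10}$, the conclusion of Theorem 2.3(i) holds for $g_i$ with conditional probability at least $9/10$.

The form $\langle v,K_yv\rangle$ is almost surely positive definite on $\mathcal K$. Indeed, a null vector of this form would also be annihilated by row $i'$. It would then be a multiple of $g_i$ with zero entries, contrary to Proposition 3.1.

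Row $i'$ restricts to a standard Gaussian functional on $\mathcal K$ with respect to this form, and $g_i$ spans the kernel of that functional. So the line of $g_i$ is uniformly distributed among the lines in $\mathcal K$, for the inner product defined by $K_y$.

On a uniformly random unit vector in $\mathbb C^2$, a Hermitian form is uniformly distributed between its two eigenvalues. Thus, for each $x$, the ratio
$$
\frac{n\|\Pi_xv\|^2}{N\langle v,K_yv\rangle}
$$
at $v=g_i$ is uniformly distributed between its minimum and its maximum over $\mathcal K\setminus\{0\}$. It equals $1+O(\varepsilon)$ with conditional probability at least $9/10$. Hence it equals $1+O(\varepsilon)$ for every nonzero $v\in\mathcal K$.

Averaging over $x$ shows that $N\langle v,K_yv\rangle=(1+O(\varepsilon))\|v\|^2$ on $\mathcal K$. So the compression of $n\Pi_x-I$ to $\mathcal K$ has norm $O(\varepsilon)$, which gives (6.1). A union bound over $i$ and $i'$ finishes the proof. ∎

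### 6.2. Conclusion

*Proof of Theorem 2.2.* The matrix $M^*$ satisfies our assumptions with $s(-\,\cdot)$ in place of $s$, and with the same $R$. So with probability at least $1-N^{-A}$, the bound (6.1) holds for the columns of both $G$ and $G^*$. We work on this event. Squaring and summing (6.1) gives, for every $x$,
$$
\|G^*(n\Pi_x-I)G\|_{\rm HS}+\|G(n\Pi_x-I)G^*\|_{\rm HS}\le C\varepsilon\|G\|_{\rm HS}^2.\tag{6.2}
$$

Fix a block $o$. Let $M_o$ be the $W\times N$ matrix of the rows of $M$ in this block, and let $H$ be the $N\times W$ matrix of the corresponding columns of $G$. Let the columns of $Q$ be an orthonormal basis for the kernel of the other $N-W$ rows. Then $H=Q(M_oQ)^{-1}$.

Given the other rows, the rows of $M_oQ$ are independent Gaussian vectors with covariance $\Sigma=Q^*K_oQ$. This matrix is positive definite because $M_oQ$ is invertible. Hence $X=M_oQ\Sigma^{-1/2}$ has i.i.d. standard complex Gaussian entries, and we have the exact identity
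$$
H^*K_oH=(XX^*)^{-1}.\tag{6.3}
$$

The matrix $NK_o$ is a convex combination of the matrices $n\Pi_x$. So (6.1) and (6.3) show that both the trace and the norm of
$$
H^*H-N(XX^*)^{-1}
$$
are $O(\varepsilon\|H\|_{\rm HS}^2)$. The trace bound gives $\|H\|^2_{\rm HS}\le2NW\tau$. The diagonal case of (6.1) for $G^*$ gives $\|G\|^2_{\rm HS}\le2n\|H\|_{\rm HS}^2\le4N^2\tau$.

Since $G\Pi_oG^*=HH^*$, we conclude with the help of (6.2) that
$$
\|GG^*-nHH^*\|\le C\varepsilon N^2\tau,\qquad\Big\|nH^*H-\frac{N^2}W(XX^*)^{-1}\Big\|\le C\varepsilon N^2\tau.
$$
The matrices $HH^*$ and $H^*H$ have the same nonzero eigenvalues. Weyl's inequality now proves (2.3).

In the basis of left singular vectors of $M$, the entries of $G^*(n\Pi_x-I)G$ are $\langle v_j,(n\Pi_x-I)v_{j'}\rangle/(\lambda_j\lambda_{j'})$. Thus (2.4) follows from (6.2). The second term in (6.2) gives the same bound for the left singular vectors. The tail bound for $\tau$ is Lemma A.2. ∎

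*Proof of Theorem 2.1.* By [Ed], the variable $\xi=W\lambda_1(X)^2$ is exponential with mean one. The density of $1/\xi$ is $t^{-2}e^{-1/t}\le1$.

By Theorem 2.2, outside an event of probability $16\varepsilon^{1/2}+N^{-A}$, we have $\tau\le\varepsilon^{-1/2}$ and
$$
\big|(N\lambda_1(M))^{-2}-\xi^{-1}\big|\le C\varepsilon^{1/2}.
$$
Also $N^{-A}\le C\varepsilon^{1/2}$. Therefore
$$
\mathbb P(N\lambda_1(M)\le r)=\mathbb P(\xi\le r^2)+O(\varepsilon^{1/2})
$$
uniformly in $r$, which is the first claim.

For the second, $(N\lambda_1(M))^{-2}\le N^{-2}\|G\|_{\rm HS}^2\le4\tau$ with probability at least $1-N^{-A}$, and $\mathbb P(4\tau\ge r^{-2})\le64r^2$. ∎

## Appendix A. Preliminary estimates

**Lemma A.1.** *The tables $k$ for which $\bar k$ is not central carry a fraction at most $e^{-cW}$ of the mass $\sum_{k\in\mathcal T}\int w(k,u)\,du$.*

*Proof.* We use coordinates with $u_o=0$, and put $\ell_*=\sum_e\ell_e(WS_e)$. On $[0,W]$ we have $\ell_e''\ge c/W$, and $\ell_e'(WS_e)=O(1/W)$. If $\bar k$ is not central, then $\|k-WS\|_2^2\ge\|\bar k-WS\|_2^2\ge cnW^2$. Hence
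$$
\sum_e\ell_e(k_e)\ge\ell_*+cnW-Cn.
$$

Let $\Delta_y$ be the oscillation of $u$ on $y+\mathcal S$. We have $\mathcal H=\sum_y(f_y-\sum_xS_{yx}u_x)$. Each term is nonnegative, and is at least $\alpha\Delta_y-\log(1/\alpha)$. Also $1/p_{oo}\le e^{\Delta_o}/\alpha$. Since $W\ge2/\alpha$, it follows that
$$
e^{-W\mathcal H}/p_{oo}\le C^ne^{-\sum_y\Delta_y}.
$$
Using the increments of $u$ along a spanning tree as coordinates, we see that the integral of the right side is at most $C^n$.

For a table, $Z_o(k/W,u)\le\prod_{x\ne o}q_x=1$. There are at most $(W+1)^{n/\alpha}$ tables. So the non-central mass is at most $W^{Cn}e^{-\ell_*-cnW}$.

For a lower bound on the total mass, round the numbers $Ws(a)$ to integers with sum $W$. This gives a translation invariant table with $|k_e-WS_e|\le1$, so $\sum_e\ell_e(k_e)\le\ell_*+Cn$. If $\|u\|_\infty\le1/W$, then $W\mathcal H\le2n$, and a single tree in (3.1) shows that $Z_o\ge c^n$. The total mass is therefore at least $W^{-Cn}e^{-\ell_*}$. The lemma follows because $W$ is large. ∎

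**Lemma A.2.** *If $X$ is a $W\times W$ matrix of i.i.d. standard complex Gaussians and $\tau=W^{-1}\operatorname{Tr}(XX^*)^{-1}$, then $\mathbb P(\tau\ge t)\le16/t$.*

*Proof.* Let $a$ be an independent standard complex Gaussian vector, and put $Y=\|X^{-1}a\|^2$. Given $X$, the variable $Y$ has mean $W\tau$ and second moment at most $2(W\tau)^2$. By the Paley–Zygmund inequality, $\mathbb P(Y\ge W\tau/2\mid X)\ge1/8$.

The quantity $\|X^{-1}e_1\|^{-1}$ is the distance from the first row of $X$ to the span of the others. By unitary invariance, $Y$ therefore has the law of $\|a\|^2/\xi$, where $\xi$ is an independent exponential variable with mean one. Thus
$$
\mathbb P(\tau\ge t)\le8\,\mathbb P(Y\ge Wt/2)\le16/t.\qquad∎
$$
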